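# Partial regularity of Lagrangian area-minimizing currents in symplectic four-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an integral current which minimizes area among Lagrangian currents in a symplectic four-manifold with a compatible metric is smooth on an open dense subset of its support, and at almost every point of multiplicity one. We assume neither exactness, nor finite genus, nor rationality of the symplectic class. In particular, every Lagrangian homology class of a closed symplectic four-manifold contains a partially regular minimizer. Such currents may contain arbitrarily thin tubes, so no uniform lower density bound holds. The main step is to show that these tubes form a forest with a universally bounded number of edges.

## 1. Introduction

This paper develops a regularity theory for currents that minimize area under the Lagrangian constraint alone. Schoen and Wolfson [SW99, SW01] proposed this problem as a route to minimal and special Lagrangian submanifolds. The Federer–Fleming theorem gives a minimizer in every homology class that contains a Lagrangian cycle. The question is whether this minimizer is regular anywhere.

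The difficulty was found by Minicozzi [Min95]. The cylinders $\mathbb S^1_\varepsilon\times\mathbb R\subset\mathbb C^2$ minimize area among Lagrangian surfaces, and their mass in the unit ball tends to zero with $\varepsilon$. The usual monotonicity formula, lower density bound and height bound therefore fail. Small excess does not, on its face, prevent thin tubes from being attached to an almost flat sheet at a dense set of points.

Existing theories avoid these tubes through their hypotheses. Schoen and Wolfson [SW01] minimize among maps from a fixed surface, which lift locally to the Heisenberg group. Their optimal regularity theorem was extended to stationary parametrized varifolds by Pigati and Rivière [PR24], and the minimizing cones of their problem were determined in [GLO26]. Other recent results concern graphs [BOS26] or currents with single-valued harmonic phase [Din26].

The closest work is that of Orriols [Orr24], who proved dense regularity for *Legendrian* minimizing currents in all dimensions. He asks for the corresponding theorem for Lagrangian homology minimizers, and identifies the control of Minicozzi's thin regions as the obstacle. We obtain this control, and answer the question, in four-manifolds.

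### 1.1. Main results

Let $(M^4,\omega)$ be symplectic, with a smooth compatible metric $g$. An integral $2$-current is *Lagrangian* if $\omega$ vanishes on almost all its tangent planes. It is *locally minimizing* if every point off its boundary has a neighborhood in which adding a compactly supported Lagrangian integral cycle does not decrease the mass. A point of the support is *regular* if near it the current is an integer multiple of a smooth embedded surface.

**Theorem 1.1 (partial regularity).** *Let $T$ be a locally minimizing Lagrangian integral current in $M$. The following hold in $M\setminus\operatorname{spt}\partial T$.*

1. *The regular set is open and dense in $\operatorname{spt}T$.*
2. *$\|T\|$-almost every point of multiplicity one is regular.*
3. *The points of $\operatorname{spt}T$ of density zero form a set of Hausdorff dimension at most one. Hence $\operatorname{spt}T$ is rectifiable, with locally finite $\mathcal H^2$ measure.*

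*In particular, if $T$ has multiplicity one almost everywhere, its singular set is $\mathcal H^2$-null.*

**Theorem 1.2 (Lagrangian homology minimizers).** *Let $M$ be closed and connected, and let $\mathfrak a\in H_2(M,\mathbb Z)$ satisfy $[\omega](\mathfrak a)=0$. Then $\mathfrak a$ contains a cycle of least mass among its Lagrangian integral cycles, and every such cycle satisfies the conclusions of Theorem 1.1.*

**Theorem 1.3 (Lagrangian Plateau problem).** *Every compactly supported integral $1$-cycle in $\mathbb C^2$ that encloses zero symplectic area bounds a Lagrangian integral current of least mass. Every such current satisfies the conclusions of Theorem 1.1.*

The idea is as follows. The cross-section of a tube encloses a symplectic area $F$, which is conserved along the tube and forces a mass $\sqrt{4\pi|F|}$ per unit length. The thickest tubes therefore converge to an optimal branched transport network, to which Xia's regularity theorem [Xia04] applies. (Branched transport arises from flux tubes in a similar way in [CGOS18].)

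This says nothing about tubes of lower order, of which there may be infinitely many generations. To handle them we show that a tube or a flat sheet carries a much smaller flux at negligible cost. We then run an induction on the ratio between the largest and the smallest thickness considered. Acyclicity and the merging of nearby branches, which enter the counting arguments, are familiar from branched transport [BCM09]. The final excess decay follows De Giorgi's scheme, with a biharmonic limit as in [SW01, Orr24].

We do not treat higher dimensions, where thin regions are no longer one-dimensional. As in the Legendrian case, almost everywhere regularity for higher multiplicities remains open.

### 1.2. Structure of the paper

Section 2 fixes notation. Section 3 constructs Lagrangian fillings and proves existence. Section 4 states three local theorems and deduces Theorem 1.1 from them. The two that concern thin tubes are proved in Sections 5 and 6, and the $\varepsilon$-regularity theorem in Section 7.

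## 2. Preliminaries and notation

### 2.1. Flux

Write $z=(x,y)\in\mathbb R^2\times\mathbb R^2=\mathbb C^2$. Let $g_0$ be the Euclidean metric and $P=\{y=0\}$. Masses $\mathbf M$ and measures $\|T\|$ are Euclidean unless a metric is indicated. Since $g$ is compatible, Darboux coordinates can be chosen so that $g=g_0$ at any given point.

The *flux* of a compactly supported $1$-cycle $S$ is $F(S)=S(\lambda)$, where $d\lambda=\omega$. Put $\langle F\rangle=\sqrt{4\pi|F|}$. An integral $1$-cycle is a countable sum of closed Lipschitz curves, its *loops*, with additive lengths $|\gamma|$ [Fed69, 4.2.25]. The isoperimetric inequality and Stokes' theorem give
$$\langle F(S)\rangle\le \mathbf M(S),\qquad F(\partial R)=0\quad\text{if $R$ is Lagrangian and compactly supported.}\tag{2.1}$$

A *minimizer* in a convex open set $U$, for a Lipschitz metric $g$, is a Lagrangian integral current $T$ of finite mass, without boundary in $U$, such that $\mathbf M_g(T)\le\mathbf M_g(T+Z)$ for all Lagrangian integral cycles $Z$ compactly supported in $U$.

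### 2.2. Branched transport

The *cost* of a rectifiable $1$-current $\phi$ with real multiplicity $\vartheta$ is $\mathcal E(\phi)=\int\langle\vartheta\rangle\,d\mathcal H^1$. For an atomic signed measure $\nu$, put $|\nu|_*=\sum_p\langle\nu(\{p\})\rangle$. This quantity is weakly lower semicontinuous. Let $\mathcal W(\nu)$ be the infimum of $\mathcal E(\phi)$ among normal rectifiable $\phi$ with $\partial\phi=\nu$. This agrees with Xia's relaxed formulation [CDMS17, MW19]. We use three known facts.

- **(T1)** A weak limit of polyhedral cycles with locally bounded mass and cost is rectifiable and has locally finite cost [Whi99, CDMS17].
- **(T2)** If $\nu$ has finitely many atoms and total mass zero, then $\mathcal W(\nu)$ is attained by a polyhedral chain in their convex hull [Xia03].
- **(T3)** If $\mathcal E(\phi)=\mathcal W(\partial\phi)<\infty$, then $\operatorname{spt}\phi$ is a finite union of segments near each point outside $\operatorname{spt}\partial\phi$ [Xia04, Theorem 4.10].

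### 2.3. Sequences

We need to compare many orders of magnitude at once, so limits in $j$ are taken along a fixed nonprincipal ultrafilter. "For almost all $j$" refers to this ultrafilter. For positive sequences, $a\ll b$ means $a_j/b_j\to0$, and $a\lesssim b$ means that the limit is finite. We often drop the index $j$.

## 3. Lagrangian fillings and existence of minimizers

The first lemma is Allcock's isoperimetric inequality [All98]. For the control on the support, lift the curve to the Heisenberg group, apply [Orr24, Theorem A.5] and project.

**Lemma 3.1.** *A closed Lipschitz curve $\gamma$ with $F(\gamma)=0$ bounds a Lagrangian integral current of mass at most $C|\gamma|^2$, supported within distance $C|\gamma|$ of $\gamma$.*

**Lemma 3.2 (transport).** *Let $S=\sum\gamma_i$ be a sum of closed curves. Assign to each $\gamma_i$ a point $v_i$ from a finite set. Let $\psi=\sum\psi_e\,e$ be a polyhedral chain with $\partial\psi=\sum F(\gamma_i)\delta_{v_i}$, and put $L=\sum|\gamma_i|+\sum\langle\psi_e\rangle$. Then $S$ bounds a Lagrangian integral current $R$ with*
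$$\mathbf M(R)\le\mathcal E(\psi)+\sum|\gamma_i|\operatorname{dist}(v_i,\gamma_i)+CL^2,$$
*supported within distance $CL$ of the convex hull of the data.*

*Proof.* Given a segment $e$ and a number $F$, take a circle of flux $F$ through $0$ in the complex line orthogonal to $e$, and translate it along $e$. This sweeps out a Lagrangian cylinder of mass $\langle F\rangle|e|$.

Place such cylinders along the edges of $\psi$. Place another, with flux $F(\gamma_i)$, from the nearest point of each $\gamma_i$ to $v_i$. What remains to be filled is one closed curve of zero flux at each endpoint of these segments. These curves have total length at most $CL$, so Lemma 3.1 completes the proof. ∎

**Lemma 3.3 (displacement).** *Let $\gamma,\gamma':[0,1]\to\mathbb C^2$ be $L$-Lipschitz with $|\gamma-\gamma'|\le\delta$. Suppose that both are closed, or that they have the same endpoints. Let $c$ be a circle through $\gamma(1)$, in a complex line, of flux $F(\gamma'-\gamma)$. Then $\gamma'-\gamma-c$ bounds a Lagrangian integral current of mass at most*
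$$C(\delta L+\delta^{1/2}L^{3/2}),$$
*supported within distance $C(\delta+\sqrt{\delta L})$ of $\gamma$.*

*Proof.* If $L\le\delta$, apply Lemma 3.2 with $\psi=0$.

Otherwise put $\ell=\sqrt{\delta L}$. Cut the ruled strip between the curves into $k\le 2L/\ell$ quadrilaterals, with boundaries $q_1,\dots,q_k$ of length at most $C\ell$. The flux of $q_1+\dots+q_i$ is bounded by the area of the strip, hence by $C\ell^2$. Let $c_i$ be a circle with this flux through the $i$-th division point of $\gamma$, with $c_0=0$ and $c_k=c$. Each $q_i+c_{i-1}-c_i$ is a closed curve of zero flux and length at most $C\ell$. Filling them all costs at most $Ck\ell^2\le CL\ell$. ∎

*Existence in Theorems 1.2 and 1.3.* Competitors exist by [SW01] in the first case and by Lemma 3.2 in the second. The Lagrangian condition is weakly closed, so the Federer–Fleming theorems give minimizers. These are locally minimizing, since a cycle in a Darboux ball is null-homologous. ∎

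## 4. Main regularity theorems

From now on $T_j$ denotes a sequence of minimizers in $U$, for metrics with $g_j\to g_0$ uniformly and $\operatorname{Lip}g_j\le1$. Let $Y$ be the set of limits in $U$ of points $z_j\in\operatorname{spt}T_j$.

The sequence *collapses* in an open set $\Omega\subset U$ if $\|T_j\|\rightharpoonup 0$ in $\Omega$. It *flattens* if $T_j\rightharpoonup Q[\![P]\!]$ and $\|T_j\|\rightharpoonup Q\,\mathcal H^2\llcorner P$ in $U$, for some integer $Q\ge1$. A flattening sequence collapses in $U\setminus P$.

**Theorem 4.1 (thin regions).** *There is a universal $N_*$ such that, if $T_j$ collapses in $B_1$, then $Y\cap B_1$ is a locally finite forest with straight edges, at most $N_*$ of which meet $B_{3/4}$.*

**Theorem 4.2 (tubes near a sheet).** *There are universal $N$ and $h_0\in(0,1)$ such that, if $T_j$ flattens in $B_2$, then $(Y\setminus P)\cap B_{1/2}$ is covered by $N$ segments. If moreover $Y\subset\{|y|\le h_0\}$, then $Y\cap B_{1/2}\subset P$.*

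Let $\pi(x,y)=x$, $D_r=\{|x|<r\}$ and $\mathbf C_r=\{|x|<r,\ |y|<r\}$. When $\pi_\#(T\llcorner\mathbf C_r)=Q[\![D_r]\!]$, the excess is
$$E(r)=r^{-2}\big(\|T\|(\mathbf C_r)-Q|D_r|\big)=\tfrac12r^{-2}\int_{\mathbf C_r}|\vec T-\vec P|^2\,d\|T\|.$$

**Theorem 4.3 ($\varepsilon$-regularity).** *For every $Q$ there is $\varepsilon>0$ with the following property. Let $T$ be a minimizer in $\mathbf C_1$ for a smooth compatible metric with $\sup|g-g_0|+\operatorname{Lip}g\le\varepsilon$. Suppose that $T$ has density at least $Q$ almost everywhere, and that*
$$\operatorname{spt}T\subset\{|y|\le\varepsilon\},\qquad \pi_\#T=Q[\![D_1]\!],\qquad E(1)\le\varepsilon.$$
*Then $T\llcorner\mathbf C_{1/4}$ is $Q$ times the graph of the gradient of a smooth function.*

*Proof of Theorem 1.1.* Let $V$ be an open set meeting $\operatorname{spt}T$, and let $Q$ be the essential minimum of the density in $V$. Let $z\in V$ be a point at which $T$ has an approximate tangent plane of multiplicity $Q$. In suitable Darboux coordinates, the rescalings $T_j$ of $T$ at $z$ by any radii $r_j\to0$ flatten.

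By Theorem 4.2 there are $\rho=\rho(N)>0$ and $p\in P\cap B_{1/4}$ with $Y\cap\overline B_{2\rho}(p)\subset P$. Theorem 4.3 then applies to $T_j$ in $p+\mathbf C_\rho$ for almost all $j$. Thus the regular set has mass at least $cr_j^2$ in $B_{r_j}(z)$, and $z$ is not a density point of the singular set. It follows that $\|T\|$-almost every point of $V$ with density $Q$ is regular. This proves (1) and (2).

For (3), fix $\delta>0$. By Theorem 4.1 and contradiction, there is $\eta>0$ such that, if $r$ is small and $\|T\|(B_{Cr}(z))\le\eta r^2$, then $\operatorname{spt}T\cap B_r(z)$ is covered by $C/\delta$ balls of radius $\delta r/2$. Here $C$ does not depend on $\delta$. Iterating, the set of points of the support satisfying this mass bound for all $r<1/k$ has dimension at most $\log(C/\delta)/\log(1/\delta)$. Take the union over $k$ and let $\delta\to0$.

Finally, the density vanishes at $\mathcal H^2$-almost every point outside the rectifiable set that carries $T$ [Fed69, 2.10.19]. This gives the remaining assertions. ∎

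## 5. Collapsing minimizers and branched transport

Throughout this section $T_j$ collapses in $\Omega$.

### 5.1. The thickest tubes

**Proposition 5.1.** *Let $\sigma_j\to0$, and suppose that $\|T_j\|/\sigma_j$ converges in $\Omega$ to a Radon measure $\mu$. Then $\operatorname{spt}\mu$ is a locally finite union of segments.*

*Proof.* We may shrink $\Omega$ and work with ordinary subsequences.

*Step 1. Linear growth.* Let $r<r'$. Slice $T$ by a sphere between $B_r(z)$ and $B_{r'}(z)$, and fill the slice by Lemma 3.2 with $\psi=0$ and $v_i=z$. Minimality gives
$$\mu(B_r(z))\le\frac{r'}{r'-r}\,\mu\big(\overline B_{r'}(z)\setminus B_r(z)\big).$$
Iterating with $r'/r$ close to $1$ shows that $\mu(B_r(z))/r$ is nondecreasing. Hence we can choose $s=s_j\to0$ so slowly that $\sigma\ll s^2$ and $\|T\|(B_{2s}(z))\le Cs\sigma$ for all $z$.

*Step 2. The network.* Let $\{z_i\}$ be a maximal $s$-separated set. We remove from $T$, one after another, balls $B_{r_i}(z_i)$ with $s<r_i<2s$, and call $R_i$ the part removed at step $i$. We choose $r_i$ so that the new slice has length at most
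$$C\|T\|(B_{2s}(z_i))/s\le C\sigma,$$
and so that the sphere meets none of the loops created earlier. This is possible because all loops together have length at most $C\sigma/s\ll s$. The new slice is then a cycle, and we decompose it into loops.

Away from $\partial\Omega$, each loop $\gamma$ is created at a step $i(\gamma)$ and is swallowed whole at a later step $k(\gamma)$. The boundary of $R_i$ is the sum of the loops created at step $i$ minus those swallowed at that step. By (2.1),
$$\phi_j=\sigma^{-2}\sum_\gamma F(\gamma)\,[z_{i(\gamma)},z_{k(\gamma)}]$$
is a polyhedral cycle away from $\partial\Omega$. Its segments have length at most $4s$, and $|F(\gamma)|\le|\gamma|^2\le C\sigma|\gamma|$. So its mass and cost are bounded. By (T1), a subsequence converges to a rectifiable cycle $\phi$ of finite cost. Let $\mu_\phi=\langle\vartheta\rangle\mathcal H^1$ be its cost measure.

*Step 3. Lower bound.* Fix a center and let $b_r$ be the ball of radius $r$ around it. The radii for which $\partial b_r$ meets a loop have measure at most $C\sigma/s$, which we may assume summable in $j$. For almost every other radius, the slice $S_i^r$ of $R_i$ by $\partial b_r$ is a cycle. Applying (2.1) to $R_i\llcorner b_r$, we see that
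$$\nu_j^r=\sigma^{-2}\sum_iF(S_i^r)\,\delta_{z_i}$$
is the boundary of the part of $\phi_j$ coming from the loops in $b_r$. Thus $\nu_j^r\to\nu^r:=\partial(\phi\llcorner b_r)$ for almost every $r$.

Also $\sigma|\nu_j^r|_*$ is at most the length of the slice of $T$. The coarea inequality and Fatou's lemma give
$$\mu(\overline b_R)\ge\int_0^R|\nu^r|_*\,dr.$$
For $\mu_\phi$-almost every center, the right side is $(1+o(1))\mu_\phi(b_R)$ as $R\to0$, because $\phi$ has a tangent line there. Hence $\mu\ge\mu_\phi$.

*Step 4. Upper bound.* For almost every $r$, the slices of $T$ have length $O(\sigma)$ along a further subsequence. Partition a neighborhood of $\partial b_r$ into finitely many sets of diameter less than $\rho$, whose boundaries are null for $\lim|\nu^r_j|$. Move the mass in each set to one point of $\partial b_r$. This turns $\nu_j^r$ and $\nu^r$ into measures $\hat\nu_j\to\hat\nu$ on a fixed finite set, with
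$$\mathcal W(\hat\nu)\le\mathcal W(\nu^r)+C\rho|\nu^r|_*.$$
Take an optimal chain for $\hat\nu$ from (T2), correct it by a chain with coefficients $o(1)$, and multiply by $\sigma^2$. Lemma 3.2 turns the result into a competitor for $T\llcorner b_r$. Letting $j\to\infty$ and then $\rho\to0$, we get
$$\mu(b_r)\le\mathcal W(\nu^r)\le\mu_\phi(b_r).$$
Together with Step 3, this shows that $\mu=\mu_\phi$ and that $\phi\llcorner b_r$ is optimal. Now apply (T3). ∎

### 5.2. Links

A compact oriented segment $e\subset\Omega$ is a *link* if, for some $\sigma_j\to0$, the measures $\|T_j\|/\sigma_j$ converge in a convex neighborhood of $e$ to a finite nonzero measure supported on the line through $e$.

**Lemma 5.2.** *A link $e$ has a flux $F_e=(F_{e,j})$, determined up to a factor $1+o(1)$, such that $\|T_j\|/\langle F_e\rangle$ converges near $e$ to length measure on its line. There are solid cylinders $W_j$ shrinking to $e$, called sleeves, with*
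$$\partial(T_j\llcorner W_j)=S^+-S^-+S^0 .$$
*Here $S^\pm$ are cycles in the two end faces and $S^0$ is a cycle in the lateral face, with*
$$\mathbf M(S^\pm)\le2\langle F_e\rangle,\qquad F(S^\pm)=(1+o(1))F_e,\qquad\mathbf M(S^0)\ll\langle F_e\rangle.$$
*Near $e$, the mass outside the infinite cylinder extending $W_j$ is $o(\langle F_e\rangle)$.*

*Proof.* Choose cylinders around the line whose radii tend to zero so slowly that the mass outside them and the length of the lateral slice are both $o(\sigma)$.

The boundary of a cross-section is an integral slice of the lateral current. It therefore vanishes except for a set of positions of measure $o(\sigma)$. By (2.1), the fluxes of the remaining cross-sections differ by $o(\sigma^2)$. Let $F_e$ be one of these fluxes, and put $c=\lim\langle F_e\rangle/\sigma$.

By (2.1) and the coarea inequality, the limit measure is at least $c\,\mathcal H^1$. For the reverse inequality, use Lemma 3.2 to replace the part between two cross-sections of length $O(\sigma)$ by a round tube. Thus the limit is $c\,\mathcal H^1$, with $0<c<\infty$. The coarea inequality now provides the end faces. ∎

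Fix a positive sequence $\tau$, the *threshold*, and define the relatively closed set
$$X=X_\tau=\{z\in\Omega:\ \|T_j\|(B_r(z))\gtrsim\tau_j\ \text{ for every } r>0\}.$$
Compact subsets of $\Omega\setminus X$ have mass $o(\tau)$. A point of $X$ is *plain* if $X$ coincides near it with a link that has the point in its interior. Let $\Sigma$ be the closed set of the other points of $X$.

The components of $X\setminus\Sigma$ are open segments, which we call *edges*. They end on $\Sigma\cup\partial\Omega$. Each oriented edge has a flux $F_e$, with $\langle F_e\rangle\gtrsim\tau$.

**Lemma 5.3 (cuts).** *Let $W\Subset\Omega$ be open. Suppose that $X\cap\partial W$ consists of finitely many plain points, at which $X$ passes from $W$ to the exterior of $W$. Let $F_a$ be the outgoing fluxes. Then $\sum F_a=o(\max|F_a|)$, and every compact $A\subset W$ satisfies*
$$\|T_j\|(A)\le C\operatorname{diam}(W)\sum\langle F_a\rangle+o(\tau).$$

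*Proof.* Remove from $W$ a sleeve around each crossing, and shrink $W$ slightly, choosing a good slice. The restriction of $T$ to the resulting region is bounded by the inner ends of the sleeves and by a cycle of length $o(\max\langle F_a\rangle)+o(\tau)$. The first claim follows from (2.1). The second follows from Lemma 3.2 with $\psi=0$ and minimality. ∎

### 5.3. Minimality at every order

The next lemma says that, at any order of magnitude, the network is optimal and thicker objects can be used free of charge.

**Lemma 5.4.** *Let $e_1,\dots,e_k$ be nonoverlapping oriented segments, each of which is a link or lies in the closure of an edge. Let $t_j\to0$ be positive, and put $f_a=\lim F_{e_a}/t\in[-\infty,\infty]$. Let $s_a\in\mathbb R$, and let $\psi$ be a polyhedral chain in $U$ with $\partial(\psi+\sum s_ae_a)=0$. Then*
$$\sum_{f_a\text{ finite}}\big(\langle f_a\rangle-\langle f_a+s_a\rangle\big)|e_a|\le\mathcal E(\psi).\tag{5.1}$$
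*If $T_j$ flattens and $\Omega=U\setminus P$, it suffices that $\partial(\psi+\sum s_ae_a)$ be supported in $P$.*

*Proof.* By shortening the $e_a$ slightly and adding the removed ends to $\psi$, we may assume that they are disjoint links. Let $W_a$ be their sleeves.

If $f_a$ is finite, delete $T\llcorner W_a$. This saves a mass $(\langle f_a\rangle|e_a|+o(1))\sqrt t$.

If $f_a$ is infinite, put $\zeta=s_at/F_{e_a}\to0$. Replace $T\llcorner W_a$ by its image under a dilation of ratio $\sqrt{1+\zeta}$ centered on $e_a$. The dilation preserves the Lagrangian condition and multiplies fluxes by $1+\zeta$. Join each boundary loop $\gamma$ to its image by Lemma 3.3. With $L=\langle F_{e_a}\rangle$, the $g_j$-mass increases by at most
$$C\big(|\zeta|L+|\zeta|^{1/2}L^{3/2}\big)\ll\sqrt t,$$
because $|\zeta|^{1/2}L\lesssim\sqrt t$ and $\zeta,L\to0$. Each loop leaves behind a circle of flux $\zeta F(\gamma)$.

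The boundary created by these operations consists of loops of total length $O(\sqrt t)$. Apart from loops of total length $o(\sqrt t)$, they converge to the endpoints of the $e_a$. Their fluxes are cancelled, up to $o(t)$, by the boundary of
$$t\Big(\psi+\sum_{f_a\text{ finite}}(f_a+s_a)e_a\Big).$$
Correct this chain by one with coefficients $o(t)$, and close up the current by Lemma 3.2. Minimality, divided by $\sqrt t$, gives (5.1).

Now suppose that $T_j$ flattens and that $\partial(\psi+\sum s_ae_a)=\sum b_p\delta_p$, with $p\in P$. Then $\sum b_p=0$. We must supply the missing fluxes at the points $p$ at negligible cost.

Choose a disc $D\Subset P\cap U$ containing these points. Since $\sum b_p=0$, there is a closed $1$-form $\alpha$ on $P$ minus the points, vanishing outside a compact subset of $D$, which near the points equals
$$(2\pi Q)^{-1}\sum b_p\,d\arg(x-p).$$
For small $\rho$, let
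$$W=\{x\in D,\ |y|<\rho',\ |x-p|>\rho''\text{ for all }p\},\qquad\rho',\rho''\in(\rho,2\rho).$$
Choose these radii, and perturb $D$, so that $\partial(T\llcorner W)$ has finite length, with length at most $C\rho$ on the faces $|x-p|=\rho''$ and $o(1)$ on the face $|y|=\rho'$.

Apply to $T\llcorner W$ the symplectic shear $(x,y)\mapsto(x,y\pm t\alpha(x))$. For fixed $\rho$ this changes the mass by $O(t)$. A loop that is moved is too short to reach $\partial D$, so the moved loops have total length at most $C\rho$. They move by at most $Ct/\rho$. Joining them to their images by Lemma 3.3 costs at most $C(t+\rho\sqrt t)$.

The flux of a loop changes by $\pm t$ times the integral of $\alpha$ over it. So it changes only for a bounded number of loops, each within distance $C\rho$ of a point $p$ around which it winds. The total winding number of these loops around $p$ is $-Q$, because $\pi_\#(T\llcorner W)$ has multiplicity zero near $p$ and multiplicity $Q$ at most points of $D$.

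With the right sign, we have thus created the missing fluxes within distance $C\rho$ of the points $p$. Conclude as before and let $\rho\to0$. ∎

A *conductor* is either the plane $P$ in the flattening case, or a link whose flux is of larger order than the other fluxes under consideration.

**Corollary 5.5.**

**(a) Balancing.** *Suppose that near $v$ the set $X$ consists of finitely many edges ending at $v$, with outgoing directions $u_e$. Put $f_e=\lim F_e/\max_{e'}|F_{e'}|$. Then*
$$\sum f_e=0,\qquad\sum\langle f_e\rangle u_e=0.$$
*We call the edges with $f_e\ne0$ dominant at $v$.*

**(b) Cycles.** *Consider a closed path made of nonoverlapping segments of edges, all with $|F_e|\ge t$, of segments in a conductor, and of further segments of total length $G$. For $0<\kappa\le1$, the segments of edges with $|F_e|\le t/\kappa$ have total length at most $C\kappa^{-3/2}G$.*

**(c) Packing.** *There is $c>0$ such that two nonoverlapping segments of edges, of lengths at least $\ell$, cannot have corresponding endpoints within distance $c\ell$. Hence a ball of radius $R\ge\ell$ meets at most $C(R/\ell)^4$ edges of length at least $\ell$.*

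*Proof.* The first identity in (a) is Lemma 5.3. For the second, use (5.1) to replace a small star centered at $v$ by the star with the same endpoints and a nearby center.

For (b), apply (5.1) twice, adding the closed path with multiplicities $+1$ and $-1$, and average. Then use
$$2\langle f\rangle-\langle f+1\rangle-\langle f-1\rangle\ge c|f|^{-3/2}\qquad(|f|\ge1).$$

For (c), apply (b) with $t$ the smaller of the two fluxes. The count follows by covering the four-dimensional space of positions of each of the two endpoints; for segments of length exactly $\ell$, the second endpoint contributes only a bounded factor. ∎

## 6. Finiteness of the limit network

### 6.1. Networks with a small singular set

**Proposition 6.1.** *Suppose that compact subsets of $\Sigma$ have upper Minkowski dimension less than $1/10$. Then $\Sigma$ is discrete in $\Omega$, and $X$ is a locally finite forest whose vertices, the points of $\Sigma$, have degree at least three. There is a universal $N_*$ such that at most $N_*$ edges meet $B_{3r/4}(z)$ whenever $B_r(z)\subset\Omega$.*

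*Proof.* Almost every sphere with a given center misses $\Sigma$. Lemma 5.3 therefore has two consequences.

- A ball whose boundary misses $X$ contains no point of $X$. Hence plain points are dense in $X$.
- If $X$ is contained in a line near $v\in X$, then $v$ is plain. Indeed, the mass of a small ball around $v$ is $O(\max\langle F_a\rangle)$, where the $F_a$ are the crossing fluxes. After dividing by this quantity, the limit measure is nonzero and supported on the line, so it defines a link.

Fix a ball $B\Subset\Omega$ whose boundary misses $\Sigma$ and is crossed transversally by $X$. The crossing points, which we call *terminals*, are finite in number. Let $k$ be their number.

*Step 1. A finite graph.* For small $d$, cover $\Sigma\cap B$ by $n\le d^{-1/10}$ balls of radius $d$; we may take $n\geq1$. Enlarge their radii to generic values in $(2d,3d)$. Call the components of their union *clusters*. The sum of the diameters of the clusters is $G\le Cnd$.

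An edge that ends on $\Sigma\cap B$ and leaves the clusters has length at least $d$. By packing there are at most $Cn$ such edges. Hence the part of $X\cap\overline B$ outside the clusters consists of $m\le C_kn^2$ segments, which we call *pieces*. They form a graph whose vertices are the clusters and the terminals.

Call a piece *long* if its length is at least $d^{1/2}$, and put $\kappa=C(Gd^{-1/2})^{2/3}$. As $d\to0$, the quantities $G$, $md^{1/2}$ and $m\kappa$ all tend to zero.

*Step 2. A spanning forest.* Order the pieces by $|F_e|$, and let $\mathcal F$ be a maximal-weight spanning forest. A piece $e'\notin\mathcal F$ closes a cycle in $\mathcal F$, on which it has the least flux. By Corollary 5.5(b),
$$|F_{e'}|\le\kappa|F_e|\quad\text{for every long piece $e$ on this cycle.}\tag{6.1}$$
In particular all long pieces belong to $\mathcal F$.

Let $e$ be long. Both components obtained by removing $e$ from its tree contain a terminal. Otherwise, apply Lemma 5.3 to a thin neighborhood of a component without terminals and of all pieces joining its clusters. Every piece other than $e$ that leaves this set satisfies (6.1), which gives the contradiction $|F_e|\le(m\kappa+o(1))|F_e|$.

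So all long pieces lie in the union of the paths of $\mathcal F$ between terminals. This union consists of at most $2k$ *chains*, that is, arcs between its branch points and terminals. Apply the same cut argument to the part of $\mathcal F$ between two long pieces of a chain. It shows that their fluxes, oriented along the chain, agree up to a factor $1+O(m\kappa)$.

*Step 3. Straightness.* Use (5.1) to subtract this common flux along a chain and send it along the chord instead. We find that the length of the chain exceeds that of its chord by $o(1)$ as $d\to0$.

Every plain point of $B$ lies on a long piece when $d$ is small. Letting $d\to0$ along a sequence, we conclude that $X\cap B$ is contained in $2k$ segments. By the two initial observations, $\Sigma\cap B$ is finite.

There are no cycles, by Corollary 5.5(b). By Corollary 5.5(a) there are no vertices of degree one. A vertex of degree two would join collinear edges, so it would be plain. Hence $X\cap B$ has at most $2k$ edges.

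*Step 4. The universal bound.* Suppose that $B_1\subset\Omega$. Let $S(r)$ be the length of $X\cap B_r$, and let $k(r)$ be the number of terminals on $\partial B_r$. By packing, the $i$-th longest edge of $X\cap B_r$ has length at most $Ci^{-1/4}$. Thus, for almost every $r$,
$$S(r)\le Ck(r)^{3/4}\le CS'(r)^{3/4}.$$
Integrating $(S^{-1/3})'\le-c$ gives $S(7/8)\le C$. Therefore $k(r)\le C$ for some admissible $r\in(3/4,7/8)$. ∎

### 6.2. Networks near a conductor

**Proposition 6.2.** *Assume one of the following.*

- *The sequence flattens in $B_2$, and $K=P$.*
- *The sequence collapses in $B_2$, and $K$ is a line through $0$ whose compact subsegments in $B_2$ are links, with flux of larger order than that of every edge of $X\setminus K$.*

*Assume also that the conclusion of Proposition 6.1 holds in $B_2\setminus K$. Put $h=\operatorname{dist}(\cdot,K)$. Then at most $N$ edges of $X\setminus K$ meet $B_{1/2}$, and none does if $X\subset\{h\le h_0\}$. The constants $N$ and $h_0$ are universal.*

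*Proof.* For generic $r\le1$ and $d>0$, the set $\Gamma=X\cap\overline B_r\cap\{h\ge d\}$ is a finite forest. Its leaves lie on the *floor* $\{h=d\}$ or on $\partial B_r$. Call the latter *terminals*, and let $k(r,d)$ be their number.

The *core* is the union of the terminals and of the paths joining them. The other edges of $\Gamma$ are *pendant*.

*Step 1. Pendant edges descend.* Suppose that a path arrives at a vertex with $h'\ge0$. By balancing, it can be continued along another edge with $h'\ge0$. Since $h$ is convex, we can go on in this way without meeting the floor, so we eventually reach a terminal.

It follows that every component of $\Gamma$ contains a terminal. It also follows that $h'<0$ along every pendant edge, oriented away from the core. Finally, along each chain of the core, $h$ first decreases and then is nondecreasing.

*Step 2. Legs.* Let $e$ be a pendant edge starting at height $H>50d$. We claim that it begins a descending path, which we call a *leg*, that reaches height $50d$ and has all its fluxes between $|F_e|/2$ and $2|F_e|$.

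At each vertex below $e$, the incoming edge is dominant. Otherwise all dominant edges would descend, contradicting balancing. So, with $t=|F_e|$, all the limits $f$ of Lemma 5.4 below $e$ are finite. Keep $e$ and the edges below it with $f\ne0$, oriented downward. We may assume that $f=1$ on $e$.

For $d<s<H$, let $I(s)$ be the integral of $\sqrt{|f|}$ over the part of this tree above height $s$. Define, with sums over the points at height $s$,
$$\Phi(s)=\sum\sqrt{|f|},\qquad\Pi(s)=\sum\sqrt{|f|}\,|h'|.$$
Conservation of flux gives $\sum f=1$, so $\Phi\ge1$. By balancing, $\Pi$ does not change at vertices. By convexity of $h$, it does not increase as we descend. Hence $\Pi\le1$, and the Cauchy–Schwarz inequality gives $\Phi^2\le-I'$.

Now delete the part of the tree above height $s$, and join each of its ends perpendicularly to $K$. By (5.1), $I(s)\le H+s\Phi(s)$. Thus $w=I-H$ satisfies $w^2\le-s^2w'$ wherever it is positive. Integrating over $(d,2d)$ gives $w(2d)\le2d$. Since $I(2d)\ge\int_{2d}^H\Phi$, we obtain
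$$\int_{2d}^H(\Phi-1)\,ds\le4d.$$

Choose $s\in(2d,50d)$ with $\Phi(s)\le1.1$. At this height one edge has $|f|\ge1.1^{-2}$, and the others satisfy $\sum|f|\le0.04$. The flux of any edge on the path from $e$ to this one is $1$ minus a sum of some of those other fluxes. This proves the claim.

*Step 3. Counting.* Let $C_0$ be a large constant. A vertex above height $C_0d$ cannot start two pendant edges. Indeed, their legs would form a cycle through $K$ with $G\le100d$, and the leg of smaller flux would violate Corollary 5.5(b). So every vertex above that height lies in the core.

Consider two consecutive interior vertices of a chain, both above height $C_0d$. For the same reason, the edge between them has flux less than one third of that of either of their pendant edges. Three consecutive such vertices would therefore violate conservation of flux at the middle one.

By Step 1, each of the at most $2k(r,d)$ chains has at most two arcs above height $C_0d$. Let $n_r(s)$ be the number of edges meeting $B_r\cap\{h>s\}$. We have shown that
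$$n_r(C_0d)\le C\,k(r,d).\tag{6.2}$$

*Step 4. Iteration.* By (5.1), a segment of an edge contained in $\{h\le s\}$ has length at most $2s$. So the length of $X$ in $B_r\cap\{s<h\le2s\}$ is at most $Cs\,n_r(s)$. We also use that $\int k(r,d)\,dr$ is bounded by the length of $X$ above height $d$.

The part of $\partial B_r$ at heights between $s$ and $2s$ is covered by $C/s$ balls of radius $s/4$. Each of them meets at most $N_*$ edges. Hence $k(r,d)\le C/d$, and (6.2) gives $n_{0.9}(s)\le C/s$.

For small $d$, the length of $X\cap B_{0.9}$ above height $d$ is then at most $C\log(1/d)$. Choosing a good $r\in(0.8,0.9)$ in (6.2), we get $n_{0.8}(s)\le C\log(2/s)$. Therefore
$$\mathcal H^1\big(X\cap B_{0.8}\cap\{0<h\le s\}\big)\le Cs\log(2/s)\qquad(0<s\le1).$$
So there is $r\in(0.6,0.7)$ with $k(r,d)\le C$ for all $d$. If $X\subset\{h\le h_0\}$ with $h_0$ small, we can choose $r$ with $k(r,d)=0$ for all $d$. Apply (6.2) once more. ∎

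**Lemma 6.3.** *There is $\delta_0>0$ with the following property. Suppose that $X$ is a forest with at most $N_*$ edges meeting $B_3$. Let $X'\subset X$ be a union of closed edges without leaves in $B_3$. Suppose that $X'\cap B_3$ lies within distance $2\delta_0$ of a line $L$ that meets $B_{0.6}$. Let $s$ be the coordinate along $L$, with $s(0)=0$. Then there are $s_-<-2.2$ and $s_+>2.2$ such that $X'\cap B_3\cap\{s_-\le s\le s_+\}$ is empty or is a single path from $s=s_-$ to $s=s_+$.*

*Proof.* Each of the regions $2.2<\pm s<2.8$ contains a slab of width $c/N_*$ with no vertices in $B_3$. An edge of $X'$ that meets such a slab in $B_3$ must cross it. If $\delta_0$ is small, Corollary 5.5(c) allows at most one such edge in each slab. Between the two slabs, $X'$ is thus a finite forest with at most two leaves. ∎

### 6.3. Induction on the range of thicknesses

It remains to verify the hypothesis of Proposition 6.1. We do this through a statement about a single minimizer $T$ and a number $\tau>0$.

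Let $N_1$ be a large universal multiple of $N_*^2$. Fix a small $\delta\le\delta_0$ with $N_1<(2\delta)^{-1/10}$. Fix $\beta$ much larger than $N_*^2\delta^{-2}$, and put $A=100N_*\beta^{N_*+1}$.

Write $m(z,r)=\|T\|(B_r(z))$. The ball $B_r(z)$ is *$\tau$-simple* if one of the following alternatives holds:

1. $m(z,r)\le\tau r$.
2. $m(z,4r)\le10\,m(z,2r)$, and the mass in $B_{4r}(z)$ outside the $\delta r$-neighborhood of some line is at most $\tau r$.

Let $H(z,r,\tau)$ be the conjunction of the following two statements.

- **(H1)** The set of $z'\in B_r(z)$ for which $B_{\delta r}(z')$ is not $\tau$-simple is covered by $N_1$ balls of radius $\delta r$.
- **(H2)** If $B_r(z)$ is $\tau$-simple, then $B_{\delta r}(z')$ is $A\tau$-simple for every $z'\in B_{r/2}(z)$.

**Lemma 6.4.** *Let $T_j$ collapse in $\Omega$, and let $\tau'\ll\tau$. Suppose that, for every ball $B_{10r}(z)\Subset\Omega$ and every integer $k\ge0$, the property $H(z,r,A^k\tau')$ holds for almost all $j$. Then $X_\tau$ satisfies the hypothesis of Proposition 6.1.*

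*Proof.* We claim that if $z\in X$ and $B_r(z)$ is $\tau'$-simple for almost all $j$, then $z$ is plain.

By (H2), the balls $B_{\delta^kr}(z')$ are $A^k\tau'$-simple for all $k\ge1$ and $z'\in B_{r/2}(z)$. For a ball centered on $X$, the first alternative is impossible, because $A^k\tau'\ll\tau$. So for each of these balls centered on $X$, and for $B_r(z)$ itself, the set $X$ is confined near a line as in the second alternative.

Put $\sigma=m(z,4r)\gtrsim\tau$. Propositions 5.1 and 6.1 apply to $X_\sigma\subset X$ in $B_{4r}(z)$. By the doubling inequality, $X_\sigma$ meets $\overline B_{2r}(z)$. By Lemma 6.3 it is a single path near $z$. Since its vertices have degree at least three, this path is a link $e$ that crosses $B_r(z)$.

Every $z'\in X\cap B_{r/2}(z)$ lies within distance $2\delta r$ of $e$. Suppose that $\operatorname{dist}(z',e)\le2\delta^kr$. Then $z'$ and the chord $e\cap B_{4\delta^kr}(z')$ lie within distance $\delta^{k+1}r$ of one line, so $\operatorname{dist}(z',e)\le2\delta^{k+1}r$. By induction $z'\in e$, which proves the claim.

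By the claim and (H1), the part of $\Sigma$ in any small ball of radius $r$ is covered by $N_1$ balls of radius $2\delta r$. Iterating, its upper Minkowski dimension is locally at most $\log N_1/\log(1/2\delta)<1/10$. ∎

**Proposition 6.5.** *There is $\eta>0$ such that $H(0,1,\tau)$ holds for every $\tau>0$ and every minimizer in $B_{10}$ with $\|T\|(B_{10})\le\eta$, $|g-g_0|\le\eta$ and $\operatorname{Lip}g\le1$.*

*Proof.* Suppose that there are counterexamples for $\eta=1/j$, for every $j$. In any counterexample the ratio $\Lambda=\|T\|(B_{10})/\tau$ is at least $\delta$, since otherwise all balls of radius $\delta$ are simple. For each $j$, choose a counterexample $(T_j,g_j,\tau_j)$ whose ratio $\Lambda_j$ is at most twice the infimum among counterexamples for $\eta=1/j$.

Put $\sigma=\|T_j\|(B_{10})\gtrsim\tau$, and let $X=X_\tau$ and $K=X_\sigma\subset X$. By Proposition 5.1, $K$ is a locally finite union of segments, possibly empty.

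*Step 1. $X$ is a finite forest.* Let $\Omega'\Subset B_{10}\setminus K$. Then $\|T_j\|(\Omega')\le\epsilon_j\sigma_j$ for some positive $\epsilon_j\to0$. Put $\tau'=\sqrt{\epsilon}\,\tau$.

Rescale a fixed ball $B_{10r}(z)\subset\Omega'$ to $B_{10}$. For almost all $j$ the rescaled mass is at most $1/j$. For the threshold $A^k\tau'$, the rescaled ratio is at most $\sqrt{\epsilon_j}\Lambda_j/r<\Lambda_j/2$. By our choice of $\Lambda_j$, this is not a counterexample. So Lemma 6.4 and Proposition 6.1 apply in $B_{10}\setminus K$.

The edges of $X\setminus K$ satisfy $\langle F_e\rangle\ll\sigma$. Hence Proposition 6.2 applies in every ball that meets $K$ in a diameter and contains no vertex of $K$. It follows that $\Sigma$ is discrete away from the vertices of $K$. It also follows that $\Sigma$ has a bounded number of points in each small dyadic annulus around such a vertex.

Thus compact subsets of $\Sigma$ have Minkowski dimension zero. By Proposition 6.1, $X$ is a forest with at most $N_*$ edges meeting $B_7$.

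By Lemmas 5.2 and 5.3, on a compact set the measure $\|T_j\|$ is asymptotic to $\sum\langle F_e\rangle\mathcal H^1\llcorner e$. The error is of smaller order than the largest of $\tau$ and the numbers $\langle F_e\rangle$ of the edges whose closures meet the set. We now use this to verify (H1) and (H2) for almost all $j$, which is a contradiction.

*Step 2. (H1) holds.* Let $z_j\to z\in\overline B_1$. Suppose that $\overline B_{4\delta}(z)$ contains no vertex and meets at most one edge. Then $B_\delta(z_j)$ is $\tau$-simple. The first alternative holds if $X$ misses $\overline B_\delta(z)$, and the second holds otherwise.

The remaining points $z$ lie within distance $4\delta$ of a vertex or of two distinct edges. By Corollary 5.5(c), the points within distance $4\delta$ of two given edges form a set of diameter at most $C\delta$. So $N_1$ open balls of radius $\delta$ cover all the remaining points.

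*Step 3. (H2) holds.* Suppose that $B_1$ is $\tau$-simple, and let $z_j\in B_{1/2}$ converge to $z$. Put $l_e=\lim\langle F_e\rangle/\tau\in(0,\infty]$. There is $a\in\{\beta,\beta^2,\dots,\beta^{N_*+1}\}$ such that no $l_e$ lies in $(a,\beta a]$. Call an edge *heavy* if $l_e>\beta a$, and *light* otherwise.

The light edges contribute at most $8\delta N_*a\tau<A\tau\delta$ to the mass of $\overline B_{4\delta}(z)$. So if no heavy edge meets $\overline B_\delta(z)$, then $B_\delta(z_j)$ is $A\tau$-simple.

Suppose that a heavy edge does meet $\overline B_\delta(z)$. By conservation of flux, the union $X'$ of the heavy edges has no leaves. Hence $m(0,1)>\tau$, and $B_1$ satisfies the second alternative. Let $L$ be the limit of its lines.

A point of $X'\cap B_3$ at distance more than $2\delta$ from $L$ would produce a mass at least $\beta\delta\tau>\tau$ outside the $\delta$-neighborhood of $L$. So Lemma 6.3 applies, and $X'$ is a single path near $\overline B_{4\delta}(z)$.

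At each vertex of this path, Corollary 5.5(a) shows that its direction and its relative flux change by at most $CN_*/\beta$. By the choice of $\beta$, the path therefore stays within distance $\delta^2/2$ of a line, and its flux is nearly constant. Only light edges lie outside the $\delta^2$-neighborhood of that line. The path also gives $m(z_j,4\delta)\le10\,m(z_j,2\delta)$. Thus $B_\delta(z_j)$ is $A\tau$-simple. ∎

*Proof of Theorems 4.1 and 4.2.* Let $\tau_j$ be the minimum of $\|T_j\|(B_{1/j}(z))$ over the points $z\in\operatorname{spt}T_j$ at distance at least $2/j$ from the boundary of the given ball. Take $\tau_j=1$ if there are no such points. Then $\tau_j>0$, and $X_\tau=Y$ wherever the sequence collapses.

By Proposition 6.5 and scaling, Lemma 6.4 applies there. Theorem 4.1 now follows from Proposition 6.1, and Theorem 4.2 from Proposition 6.2. ∎

## 7. Biharmonic approximation and excess decay

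Constants in this section may depend on $Q$. Put $h_1=h_0/100$. We say that $T$ is *flat* in $\mathbf C_r$ if $\operatorname{spt}T\cap\mathbf C_r\subset\{|y|\le h_1r\}$ and $\pi_\#(T\llcorner\mathbf C_r)=Q[\![D_r]\!]$.

**Lemma 7.1 (excess improvement).** *There are $\theta,\varepsilon_1\in(0,1)$ with the following property. Let $T$ be a flat minimizer in $\mathbf C_1$, with density at least $Q$ almost everywhere. Suppose that $0\in\operatorname{spt}T$, that $g(0)=g_0$, and that*
$$\max\{E(1),\ \operatorname{Lip}(g)/\varepsilon_1\}\le\bar E\le\varepsilon_1$$
*for some $\bar E>0$. Then, after a unitary rotation within distance $C\bar E^{1/2}$ of the identity, $T$ is flat in $\mathbf C_\theta$, its support there lies in $\{|y|\le h_1\theta^2\}$, and $E(\theta)\le\theta\bar E$.*

*Proof.* Fix a small $\theta$, and consider a sequence satisfying the hypotheses with $\varepsilon_1\to0$. Then $\bar E\to0$ and $\operatorname{Lip}g\ll\bar E$. It suffices to prove the conclusion along a subsequence.

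*Step 1. Lipschitz approximation and height.* The standard Lipschitz approximation [DLS14, Proposition 2.2] does not use minimality. It gives a $Q$-valued $C$-Lipschitz map on $D_{3/4}$ whose graph agrees with $T$ outside a set of measure at most $C\bar E$. Since the density is at least $Q$, the $Q$ values coincide almost everywhere on the good set. Their average $f$ therefore satisfies
$$\mathbf M\big((T-Q\,\mathrm{graph}f)\llcorner\mathbf C_{3/4}\big)+\int|Df|^2+\int|\operatorname{curl}f|\le C\bar E.$$
The last bound holds because $\operatorname{curl}f=0$ almost everywhere on the good set.

Thus $f$ converges uniformly to a constant $y_0$ with $|y_0|\le h_1$, and $T_j$ flattens onto $P+(0,y_0)$. Apply Theorem 4.2 in $B_{1/2}((0,y_0))$. Since $0\in\operatorname{spt}T$, we find that $y_0=0$ and that the height of $\operatorname{spt}T$ over $D_{1/10}$ tends to zero.

After subtracting its mean, $f/\bar E^{1/2}$ converges weakly in $H^1$ to a gradient $\nabla u$. Let $\mathbf e(V)=\|T\|(\pi^{-1}V)-Q|V|$ be the excess measure. Expand the area on the part of the good set where $|Df|$ is small; the complement of this part has measure tending to zero. We obtain
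$$\liminf\frac{\mathbf e(V)}{\bar E}\ge\frac Q2\int_V|D^2u|^2\qquad\text{for every open }V\subset D_{3/4}.\tag{7.1}$$

*Step 2. The comparison current.* For almost every $r\in(1/20,1/10)$, the following holds along a subsequence. The slice of $T$ over $\partial D_r$ is $Q\Gamma+R$, where $\Gamma$ is the graph of $f|_{\partial D_r}$, and
$$\mathbf M(R)+\int_{\partial D_r}|\partial_{\rm tan}f|^2\le C\bar E.$$

Divide $\partial D_r$ into arcs of length about $\rho$. Assign each loop of $R$ to an arc that its projection meets. Let $t_a$ be the total flux assigned to the arc $a$, so that $\sum\langle t_a\rangle\le C\bar E$.

On each arc, add to $f$ a tangential bump of size at most $C|t_a|/\rho$, chosen to change the flux of $Q\Gamma$ by $t_a$. Call the new function $\tilde f$ and its graph $\tilde\Gamma$. The slice of $T$ has zero flux, so $\tilde f$ has zero circulation. Moreover $\tilde f-f$ is $O_\rho(\bar E^2)$ in $C^1$.

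Apply Lemma 3.3 on each arc. Then apply Lemma 3.2, with $\psi=0$, to the resulting circles and the loops of $R$. This fills $Q\Gamma+R-Q\tilde\Gamma$ by a Lagrangian current of mass at most
$$C\sum_a\big(|t_a|+\rho|t_a|^{1/2}\big)+C(\rho+o(1))\bar E+C\bar E^2\le(C\rho+o(1))\bar E.$$
Here we used that the height tends to zero. By Lemma 3.3, we may also mollify the polar components of $\tilde f$ at an additional cost $o(\bar E)$.

Let $w$ be the biharmonic function on $D_r$ with $\nabla w=\tilde f$ on $\partial D_r$. The graph of $\nabla w$ is Lagrangian, its height tends to zero, and its area is at most $|D_r|+\frac12\int|D^2w|^2$. Minimality gives
$$\mathbf e(D_r)\le\frac Q2\int_{D_r}|D^2w|^2+(C\rho+o(1))\bar E.$$

The normalized boundary data are bounded in $H^1(\partial D_r)$, so they converge in $H^{1/2}$ to the trace of $\nabla u$. Let $u_r$ be the biharmonic function with this gradient trace. Letting $j\to\infty$ and then $\rho\to0$, we obtain
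$$\limsup\frac{\mathbf e(D_r)}{\bar E}\le\frac Q2\int_{D_r}|D^2u_r|^2\le\frac Q2\int_{D_r}|D^2u|^2.$$
Together with (7.1), this shows that $u$ is biharmonic in $D_r$ and that $\mathbf e/\bar E\rightharpoonup\frac Q2|D^2u|^2\,dx$ there.

*Step 3. Tilting.* Let $P'$ be the graph of the symmetric matrix $\bar E^{1/2}D^2u(0)$. It is a Lagrangian plane, and hence the image of $P$ under a unitary rotation within distance $C\bar E^{1/2}$ of the identity. Expand
$$|\vec T-\vec P'|^2=|\vec T-\vec P|^2-2(\vec T-\vec P)\cdot(\vec P'-\vec P)+|\vec P'-\vec P|^2 .$$
Use the convergence of $\mathbf e$ for the first term, and the weak convergence of $Df/\bar E^{1/2}$ for the second. This gives
$$\frac1{\bar E}\int_{\pi^{-1}(D_{2\theta})}|\vec T-\vec P'|^2\,d\|T\|\longrightarrow Q\int_{D_{2\theta}}|D^2u-D^2u(0)|^2\le C\theta^4,$$
by the interior estimates for biharmonic functions. So the excess with respect to $P'$ at scale $\theta$ is at most $C\theta^2\bar E\le\theta\bar E$, if $\theta$ is small. The assertions on height and flatness follow from Step 1 and the constancy theorem. ∎

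*Proof of Theorem 4.3.* Let $z\in\operatorname{spt}T\cap\mathbf C_{1/3}$. Normalize $g(z)$ by a linear symplectic map close to the identity. If $\varepsilon$ is small, Lemma 7.1 applies at scale $1/2$ around $z$, with $\bar E$ as small as we wish. It can be iterated, because $\operatorname{Lip}g$ is multiplied by $\theta$ at each step.

The excess at scale $\theta^k/2$ is then at most $\theta^k\bar E$, and the successive rotations have size at most $C\theta^{k/2}\bar E^{1/2}$. The height bounds place $\operatorname{spt}T$ in a cone of small slope around $z+P$, for every such $z$. Hence $T\llcorner\mathbf C_{1/4}$ is $Q$ times a Lipschitz graph. The decay of the excess and Campanato's criterion show that this graph is $C^{1,1/2}$.

The graph is Lagrangian and Hamiltonian stationary. A $C^1$ Hamiltonian stationary Lagrangian submanifold is smooth when the metric is smooth and compatible [BCW23]. This completes the proof. ∎

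## References

[All98] D. Allcock, *An isoperimetric inequality for the Heisenberg groups*, Geom. Funct. Anal. 8 (1998).

[BCM09] M. Bernot, V. Caselles, J.-M. Morel, *Optimal transportation networks*, Lecture Notes in Math. 1955, Springer, 2009.

[BCW23] A. Bhattacharya, J. Chen, M. Warren, *Regularity of Hamiltonian stationary equations in symplectic manifolds*, Adv. Math. 424 (2023).

[BOS26] A. Bhattacharya, G. Orriols, A. Skorobogatova, *Sharp partial regularity of Hamiltonian stationary and special Lagrangian graphs*, arXiv:2608.27324.

[CDMS17] M. Colombo, A. De Rosa, A. Marchese, S. Stuvard, *On the lower semicontinuous envelope of functionals defined on polyhedral chains*, Nonlinear Anal. 163 (2017).

[CGOS18] S. Conti, M. Goldman, F. Otto, S. Serfaty, *A branched transport limit of the Ginzburg–Landau functional*, J. Éc. polytech. Math. 5 (2018).

[DLS14] C. De Lellis, E. Spadaro, *Regularity of area minimizing currents I: gradient $L^p$ estimates*, Geom. Funct. Anal. 24 (2014).

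[Din26] Q. Ding, *Hamiltonian stationary Lagrangian currents in Ricci-flat Kähler manifolds*, arXiv:2609.14444.

[Fed69] H. Federer, *Geometric measure theory*, Springer, 1969.

[GLO26] F. Gaia, X. Li, G. Orriols, *All stable Schoen–Wolfson cones are minimizing*, arXiv:2611.27966.

[Min95] W. Minicozzi, *The Willmore functional on Lagrangian tori: its relation to area and existence of smooth minimizers*, J. Amer. Math. Soc. 8 (1995).

[MW19] A. Marchese, B. Wirth, *Approximation of rectifiable 1-currents and weak-∗ relaxation of the h-mass*, J. Math. Anal. Appl. 479 (2019).

[Orr24] G. Orriols, *Existence and partial regularity of Legendrian area-minimizing currents*, arXiv:2406.09378.

[PR24] A. Pigati, T. Rivière, *A variational theory for the area of Legendrian surfaces*, arXiv:2405.06955.

[SW99] R. Schoen, J. Wolfson, *Minimizing volume among Lagrangian submanifolds*, Proc. Sympos. Pure Math. 65 (1999).

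[SW01] R. Schoen, J. Wolfson, *Minimizing area among Lagrangian surfaces: the mapping problem*, J. Differential Geom. 58 (2001).

[Whi99] B. White, *Rectifiability of flat chains*, Ann. of Math. 150 (1999).

[Xia03] Q. Xia, *Optimal paths related to transport problems*, Commun. Contemp. Math. 5 (2003).

[Xia04] Q. Xia, *Interior regularity of optimal transport paths*, Calc. Var. Partial Differential Equations 20 (2004).
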